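# Sparse Power Sum Approximations and Deterministic Counting of Contingency Tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a deterministic algorithm which approximates the number of $m\times n$ non-negative integer matrices with arbitrary prescribed row and column sums within relative error $\epsilon$. Its complexity is quasi-polynomial in $mn/\epsilon$ and polynomial in the number of digits of the sums. The same holds for volumes of transportation polytopes. The algorithm rests on a coefficient-wise approximation, valid after smoothing, of the complete symmetric polynomials of all degrees by polynomials in polylogarithmically many power sums. If the product of the largest row sum and the largest column sum is at most $N^{1-\delta}$, where $N$ is the total sum and $\delta>0$ is fixed, we obtain a deterministic fully polynomial approximation scheme.

*Key words:* contingency tables, deterministic approximation algorithms, symmetric functions, transportation polytopes.

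## 1. Introduction and main results

**(1.1) Contingency tables.** Let $R=(r_1\ge\dots\ge r_m)$ and $C=(c_1\ge\dots\ge c_n)$, where $m,n\ge2$, be positive integer vectors with the same sum $N$. A *table* with *margins* $R,C$ is a non-negative integer matrix $D=(d_{ij})$ with row sums $R$ and column sums $C$. We denote the number of tables by $T=T(R,C)$. It can be computed in polynomial time if $m$ and $n$ are fixed [Ba94] or if the row sums are bounded [MH11], but the problem is $\#P$-hard even for $m=2$ [D+97].

Our starting point is Barvinok's paper [Ba05]. It gives a randomized polynomial time approximation scheme for bounded margins. It also gives, for bounded row sums, a deterministic algorithm of $m^{O(\log n)}$ complexity which approximates $T$ within a factor of $(1-\epsilon)^N$.

Randomized approximation is now well understood. After results for large margins [D+97], for fixed $m$ [CD03] and, in quasi-polynomial time, for smooth margins [B+10], a fully polynomial randomized scheme for arbitrary margins appeared in the preprint [OA26]; see also [CL26].

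Much less is known about deterministic algorithms. There is a fully polynomial scheme for fixed $m$ [G+10], and there are asymptotic formulas for $r_1c_1=o(N^{2/3})$ [GM08] and for smooth margins [BH12]. For arbitrary margins, Brändén, Leake and Pak [B+23] approximate $T$ within a factor of
$$e^{m+n-1}\prod_{i\ge2}(r_i+1)\prod_j(c_j+1);$$
see [LM26] for a recent extension and a survey. Derandomizing the permanent estimator of [Ba05] meets the obstacle that the recent deterministic algorithms for an $N\times N$ permanent still lose a factor of $e^{N^{1-o(1)}}$ [DJ26], [K+26].

We achieve relative error $\epsilon$ with no assumption on the margins or on the dimensions.

**(1.2) Theorem.** *There is a deterministic algorithm which, given $R$ and $C$ in binary and $0<\epsilon<1/2$, approximates $T(R,C)$ within relative error $\epsilon$ using*
$$\left(\frac{mn}{\epsilon}\right)^{O(\ln^2(mn/\epsilon))}(\ln N)^{O(1)}$$
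*bit operations. The implied constants are absolute.*

For positive real margins, let $V(R,C)$ be the volume of the transportation polytope of non-negative real matrices with margins $R,C$, measured in the coordinates $d_{ij}$ with $i,j\ge2$. The deterministic estimates of [B+23] and [BR21] for general margins lose a factor at least exponential in $m+n$.

**(1.3) Corollary.** *For rational margins, $V(R,C)$ can be approximated deterministically within relative error $\epsilon$ in time $(mn/\epsilon)^{O(\ln^2(mn/\epsilon))}$ times a polynomial in the size of the input.*

One would like to have polynomial complexity in Theorem 1.2. We do not prove this in general, but we do prove it for sparse tables. The following result derandomizes the scheme of [Ba05] and extends it from bounded margins to margins almost as large as $\sqrt N$.

**(1.4) Theorem.** *Let us fix $\delta>0$. There is a deterministic algorithm which, given margins with $r_1c_1\le N^{1-\delta}$, approximates $T(R,C)$ within relative error $\epsilon$ in time polynomial in $N$ and $1/\epsilon$.*

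Here $N^2\le mn\,r_1c_1\le mnN$, so $N\le mn$ and the complexity is polynomial in the size of the input.

**(1.5) Power sums.** Let $h_r(\mathbf x)$ be the complete symmetric polynomials and let $\psi_k(\mathbf x)=\sum_jx_j^k$ be the power sums. Then
$$\sum_{r\ge0}h_r(\mathbf x)=\prod_j\frac1{1-x_j}=\exp\Big\{\sum_{k\ge1}\frac{\psi_k(\mathbf x)}k\Big\},$$
and $T$ is the coefficient of $\mathbf x^C$ in $h_{r_1}\cdots h_{r_m}$; see Chapter 7 of [St99]. In [Ba05], a polynomial $h_r$ of fixed degree is replaced by a polynomial in few linear forms. We use few power sums instead: the numbers $1/k$ are replaced by a sparse non-negative sequence $a_k$. This works in all degrees, provided the coefficients are smoothed.

We write $f[k]$ for the coefficient of $z^k$ in a power series $f(z)$, and $f\preceq g$ if $f[k]\le g[k]$ for all $k$. A series $f$ is called *$\gamma$-flat* if
$$f[k]\ \ge\ f[k+1]\ \ge\ \frac{f[k]}{1+\gamma}\ >\ 0\qquad\text{for all }k\ge0 .$$

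**(1.6) Theorem.** *Let us fix $\kappa\ge2$. For every positive integer $p$ there are non-negative rational numbers $a_1,a_2,\dots$ with the following properties. Let $K$ be a power of $2$ and let*
$$g_K(z)=\exp\Big\{\sum_{k\le K}\frac{z^k}k\Big\},\qquad \tilde g_K(z)=\exp\Big\{\sum_{k\le K}a_kz^k\Big\}.$$

1. *Only $O(p)$ of the numbers $a_k$ with $K/2<k\le K$ are non-zero. Their sum is at most $1$, and they can be listed in time polynomial in $p$ and $\ln K$.*
2. *If $P$ is a product of $p+1$ series, each of them $(\kappa p/K)$-flat, then*
$$e^{-\theta}Pg_K\preceq P\tilde g_K\preceq e^{\theta}Pg_K,\qquad\text{where }\theta=\kappa^{-p}\log_2K .$$

**(1.7) The plan of the proof.** We set aside the $O(p)$ largest rows and columns, where $p$ is logarithmic, and use $\tilde g_K$ in all remaining cells. The rows and columns set aside supply the factor $P$. To make its factors flat, we allow a few diagonal entries to be negative, at an exponential penalty. We then remove the matrices with negative entries by truncated inclusion-exclusion (Section 4). The resulting sums are computed by dynamic programming (Section 5).

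Several tools are borrowed. Lemma 2.1 is a classical monotonicity property. Lemma 2.2 comes from the theory of Lorentzian polynomials [BH20], applied to tables as in [B+23]. Exponential penalties are familiar from volume computation [AK91], and rounding followed by dynamic programming was used for counting by Dyer [Dy03].

## 2. Preliminaries: three inequalities for tables

In this section the margins need not be ordered. A *line* is a row or a column. Throughout the paper, $\sigma=m+n$.

**(2.1) Lemma.** *Consider the tables which vanish on a given set of cells, none of which lies in row $a$ or in row $i$. Let us change the sums of these two rows, keeping their total and not increasing the absolute value of their difference. Then the number of tables does not decrease. The same holds for columns.*

*Proof.* Let us fix the other rows. The two rows must then have certain column sums $s_1,\dots,s_n\ge0$. The number of ways to fill them is the coefficient of $z^{r_a}$ in $\prod_j(1+z+\dots+z^{s_j})$, and this polynomial is symmetric and unimodal. ∎

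Subtracting $k$ from the cell in question and applying the lemma to rows and then to columns, we get
$$\#\{D:\ d_{ab}\ge k\}\ \ge\ \#\{D:\ d_{ij}\ge k\}\qquad\text{if }r_a\ge r_i,\ c_b\ge c_j,\ k\ge0. \tag{2.1.1}$$

A function $\phi:\mathbb Z\to\mathbb R_+$ is *log-concave* if its support is an interval and $\phi(d)^2\ge\phi(d-1)\phi(d+1)$ for all $d$.

**(2.2) Lemma.** *Let us fix a cell $(a,b)$ and log-concave functions $\phi_{ij}$ for the other cells. Let $F(t)$ be the sum of $\prod_{(i,j)\ne(a,b)}\phi_{ij}(d_{ij})$ over all integer matrices with margins $R,C$ and $d_{ab}\ge t$. If these sums are finite, then $F(t)^2\ge F(t-1)F(t+1)$ for all $t\in\mathbb Z$.*

*Proof.* A homogeneous polynomial $\sum f_\alpha\mathbf x^\alpha$ is denormalized Lorentzian if $\sum f_\alpha\mathbf x^\alpha/\alpha!$ is Lorentzian. We use three facts from [BH20] (Example 2.26, Corollary 3.8 and Proposition 4.4). A bivariate form with log-concave coefficients is denormalized Lorentzian. Products of denormalized Lorentzian polynomials are denormalized Lorentzian. The coefficients of such polynomials satisfy $f_\alpha^2\ge f_{\alpha+\mathbf e_i-\mathbf e_j}f_{\alpha-\mathbf e_i+\mathbf e_j}$, where the $\mathbf e_i$ are the coordinate vectors.

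Let $\phi_{ab}$ be the indicator of the non-negative integers. These facts apply to
$$\prod_{i,j}\ \sum_{d=-L}^L\phi_{ij}(d)\,x_i^{L+d}y_j^{L-d}.$$
The coefficient of $(y_b/x_a)^t\prod_ix_i^{nL+r_i}\prod_jy_j^{mL-c_j}$ in this polynomial tends to $F(t)$ as $L\to\infty$. ∎

**(2.3) Border cells.** The cells of the first row and of the first column are called *border cells*. Their entries are determined by the others:
$$d_{i1}=r_i-\sum_{j\ge2}d_{ij},\qquad d_{1j}=c_j-\sum_{i\ge2}d_{ij},\qquad d_{11}=r_1-\sum_{j\ge2}c_j+\sum_{i,j\ge2}d_{ij}, \tag{2.3.1}$$
where $i,j\ge2$. For a border cell $\beta=(i,j)$, let $b_\beta=\min\{r_i,c_j\}$. For $\tau\ge0$, let $T^\pm_\tau(R,C)$ be the number of integer matrices with margins $R,C$ which are non-negative off the border and satisfy $d_\beta\ge\mp\lfloor\tau b_\beta\rfloor$ on the border. Thus $T^-_\tau\le T\le T^+_\tau$.

**(2.4) Lemma.** *We have $T^-_\tau\ge(1-4\sigma^4\tau)\,T^+_\tau$.*

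*Proof.* First we show that, for any positive margins, the fraction of tables with $d_{ij}=0$ is at most $\sigma^3/b$, where $b=\min\{r_i,c_j\}$. In such a table we choose entries $d_{ij'},d_{i'j}\ge b/\sigma$. For $t=1,\dots,\lceil b/\sigma\rceil$, we subtract $t$ from these two entries and add $t$ to $d_{ij}$ and $d_{i'j'}$. The new table and the pair $(i',j')$ determine $t$ and the old table, which proves the claim.

We may assume that $4\sigma^4\tau<1$. Let us raise the lower bounds on the border from $-\lfloor\tau b_\beta\rfloor$ to $\lfloor\tau b_\beta\rfloor$, one unit at a time. At every step, subtracting the current bounds identifies our matrices with the tables for margins that are at least half the original ones. Hence a step at $\beta$ discards a fraction of at most $2\sigma^3/b_\beta$. There are at most $2\tau b_\beta$ steps at each of the $\sigma-1$ border cells. ∎

## 3. Approximation by few power sums

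For a series $f$, let $|f|$ be the series with coefficients $|f[k]|$. For a polynomial $f$, let $\|f\|=\sum_k|f[k]|$.

**(3.1) Lemma.** *Let $P=P_0P_1\cdots P_p$, where every $P_a$ is $\gamma$-flat, and let $k\ge1$. Then*
$$z^kP\preceq e^{\gamma k}P\qquad\text{and}\qquad\big|z^k(1-z)^pP\big|\preceq e^{\gamma k}\Big(\gamma+\frac pk\Big)^pP .$$

*Proof.* Let $A\subset\{1,\dots,p\}$ and $j=|A|$. In the coefficient of $z^{v+k}$ in $P_0\prod_{a\in A}P_a$, we keep the terms in which the exponent taken from $P_0$ is at least $v$. There are $\binom{k+j}j\ge(k/p)^j$ such terms, and each is at least $e^{-\gamma k}P_0[v]\prod_{a\in A}P_a[0]$. Hence
$$z^kP_0\prod_{a\in A}P_a[0]\ \preceq\ e^{\gamma k}\Big(\frac pk\Big)^{|A|}P_0\prod_{a\in A}P_a . \tag{3.1.1}$$
The case $A=\emptyset$ gives the first inequality.

By flatness, $|(1-z)P_a|\preceq P_a[0]+\gamma P_a$. We multiply these bounds over $a=1,\dots,p$, multiply by $z^kP_0$, expand, and apply (3.1.1) to every term. This gives the second inequality. ∎

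*Proof of Theorem 1.6.* Let $B$ be the least power of $2$ with $B\ge6\kappa(\kappa+1)e^{\kappa+1}$. For $k\le B$ we let $a_k=1/k$. We split every range $(2^t,2^{t+1}]$ with $2^t\ge B$ into $B$ intervals of equal length. Let $I=\{k_0,\dots,k_0+\ell-1\}$ be one of them, so $\ell\le k_0/B$. By Carathéodory's Theorem, there are numbers $\omega_k\ge0$, $k\in I$, at most $2p$ of them non-zero, such that
$$\sum_{k\in I}(\omega_k-1)f(k)=0\qquad\text{for all polynomials $f$ of degree less than }2p. \tag{3.1.2}$$
We let $a_k=\omega_k/k$. Every dyadic range then contains at most $2pB$ non-zero numbers $a_k$, and their sum is at most $1$.

Condition (3.1.2) is invariant under translation, so the weights can be found by doubling. From a solution for length $\lfloor\ell/2\rfloor$, its translate and, if $\ell$ is odd, one extra point of weight $1$, we get a solution for length $\ell$ with at most $4p+1$ points. Linear algebra reduces it to a basic non-negative solution. That solution is determined by a Vandermonde system whose integer data have size polynomial in $p$ and $\ln\ell$, so the sizes do not accumulate. This proves Part (1).

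Let $I\subset[1,K]$ and $\Delta_I=\sum_{k\in I}(a_k-1/k)z^k$. Let $\xi_k=1-k/k_0$, so $|\xi_k|\le1/B$ on $I$. We write $\Delta_I=\Delta'+\Delta''$, where
$$\Delta'=\sum_{k\in I}(\omega_k-1)\frac{1-\xi_k^p}k\,z^k,\qquad\Delta''=\sum_{k\in I}(\omega_k-1)\frac{\xi_k^p}k\,z^k .$$
Since $\sum_{k\in I}|\omega_k-1|\le2\ell$, we have $\|\Delta'\|\le4/B$ and $\|\Delta''\|\le2B^{-p-1}$.

The expression $(1-\xi_k^p)/k$ is a polynomial in $k$ of degree $p-1$. By (3.1.2), we have $\sum_k\Delta'[k]f(k)=0$ whenever $\deg f<p$. We use the identity
$$z^j=\sum_{i<p}\binom ji(z-1)^i+(z-1)^p\sum_{l=0}^{j-p}\binom{j-1-l}{p-1}z^l$$
with $j=k-k_0$. The coefficients in the last sum add up to $\binom jp\le(e\ell/p)^p$. Therefore $\Delta'=(z-1)^pQ$, where the exponents of $Q$ lie in $I$ and $\|Q\|\le(4/B)(e\ell/p)^p$.

Let $\gamma=\kappa p/K$. For $k\in I$ we have $\gamma k\le\kappa p$ and $\gamma+p/k\le(\kappa+1)p/k_0$. By Lemma 3.1,
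$$|\Delta_IP|\ \preceq\ e^{\kappa p}\left(\frac4B\Big(\frac{e(\kappa+1)}B\Big)^p+\frac2{B^{p+1}}\right)P\ \preceq\ \frac{\kappa^{-p}}B\,P .$$
There are at most $B\log_2K$ intervals $I\subset[1,K]$, so $\Delta=\sum_I\Delta_I$ satisfies $|\Delta P|\preceq\theta P$.

Finally, for $0\le t\le1$ let
$$E_t=\exp\Big\{\sum_{k\le K}\Big(\frac{1-t}k+ta_k\Big)z^k\Big\}.$$
The coefficients of $E_t$ are non-negative, and hence
$$\Big|\frac{\partial}{\partial t}(PE_t)\Big|=|\Delta PE_t|\preceq\theta PE_t .$$
Integrating the logarithmic derivative of each coefficient from $0$ to $1$, we obtain Part (2). ∎

## 4. Tables with negative entries

**(4.1) The setup.** Let $s=\sigma+\lceil\log_2N\rceil$. Let $p$ be the least odd integer with $2^p\ge c_0s^4/\epsilon$, where $c_0$ is a sufficiently large absolute constant. We let
$$w=2p+1,\qquad W=\{2,\dots,w+1\},\qquad\kappa=1000,\qquad\eta=2^{-7p},$$
and take the numbers $a_k$ of Theorem 1.6. A line is *inner* if its index exceeds $w+1$. A cell is *inner* if both of its lines are. Let
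$$G_K(D)=\prod_{(i,j)\text{ inner}}g_K[d_{ij}],$$
and define $\tilde G_K(D)$ in the same way from $\tilde g_K$. The coefficient $g_K[d]$ lies in $[0,1]$, does not decrease with $K$, and equals $1$ for $d\le K$.

Let $K_0$ be the least power of $2$ with $K_0\ge\kappa p$. A *scale* is a power $K>K_0$ of $2$ such that $K/2<\min\{r_{w+2},c_{w+2}\}$. If there are no inner cells, there are no scales. There are at most $s$ scales, and
$$T=T_0+\sum_{K\text{ a scale}}T_K,\qquad T_0=\sum_DG_{K_0}(D),\qquad T_K=\sum_D\big(G_K(D)-G_{K/2}(D)\big), \tag{4.1.1}$$
where $D$ ranges over the tables. The difference $G_K(D)-G_{K/2}(D)$ lies in $[0,1]$ and vanishes unless some inner entry exceeds $K/2$.

We call a scale $K$ *essential* if, for some inner cell $(i,j)$, at least $2^{-p}T$ tables have $d_{ij}\ge K/2$. Thus
$$T_K\le mn\,2^{-p}T\qquad\text{if $K$ is not essential}. \tag{4.1.2}$$
The algorithm will not need to know which scales are essential.

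For the rest of the section, we fix a scale $K$ and let $\gamma=\kappa p/K\le1$. The cells $(a,a)$ with $a\in W$ are called *soft*. An *array* is an integer matrix with margins $R,C$ which is non-negative outside the soft cells. Let
$$\chi_\gamma(D)=\prod_{a\in W}(1+\gamma)^{\min\{d_{aa},0\}},\qquad Y(\gamma)=\sum_{D\text{ an array}}\chi_\gamma(D).$$
Let $U_a$, $a\in W$, be independent geometric random variables with $\mathbf P(U_a\ge u)=(1+\gamma)^{-u}$ for integer $u\ge0$, so $\mathbf EU_a=1/\gamma$. Then
$$\chi_\gamma(D)=\mathbf P\big(d_{aa}\ge-U_a\text{ for all }a\in W\big),\qquad Y(\gamma)=\mathbf E\,T(R+U,C+U), \tag{4.1.3}$$
where $U$ is extended by zeros outside $W$. In particular, $Y(\gamma)$ is finite.

For $A\subset W$ with $|A|\le p$ and for $J\in\{K/2,K\}$, let $Z(A,J)$ be the sum of $\chi_\gamma(D)G_J(D)$ over the arrays with $d_{aa}<0$ for all $a\in A$. Let $\tilde Z(A,J)$ be the same sum with $\tilde G_J$ in place of $G_J$.

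**(4.2) Lemma.** *We have $e^{-\eta}Z(A,J)\le\tilde Z(A,J)\le e^\eta Z(A,J)$. This remains true if, in both sums, the conditions $d_\beta\ge0$ on the border are replaced by arbitrary lower bounds.*

*Proof.* We replace $g_J$ by $\tilde g_J$ in one inner cell $(i,j)$ at a time. Let us choose $W'\subset W\setminus A$ with $|W'|=p+1$. For $a\in W'$, consider the moves which add an integer to $d_{ia}$ and $d_{aj}$ and subtract it from $d_{aa}$ and $d_{ij}$. They preserve the margins, the border and the other inner entries. We group the matrices of the sum into classes of matrices that differ by such moves.

Let $\lambda_a=\min\{d_{ia},d_{aj}\}$. The numbers
$$v_a=d_{aa}+\lambda_a\qquad\text{and}\qquad v=d_{ij}+\sum_{a\in W'}\lambda_a$$
are constant on a class. The members of the class correspond bijectively to the non-negative integer vectors $(\lambda_a)$ with sum at most $v$. Hence the total weight of the class is a non-negative constant times $(Pg_J)[v]$ before the replacement, and the same constant times $(P\tilde g_J)[v]$ after it, where
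$$P=\prod_{a\in W'}\ \sum_{\lambda\ge0}(1+\gamma)^{\min\{v_a-\lambda,0\}}z^\lambda .$$
The factors of $P$ are $\gamma$-flat and $\gamma\le\kappa p/J$, so Theorem 1.6 applies. It remains to note that $mn\,\kappa^{-p}\log_2J\le\eta$. ∎

Next, we show that at an essential scale the negative entries add only a limited amount of weight.

**(4.3) Lemma.** *If $K$ is essential, then $Y(\gamma)\le Y(\gamma/2)\le2^wT$.*

*Proof.* The first inequality is clear. Let $U'$ be defined as $U$, with $\gamma/2$ in place of $\gamma$. Starting from the tables, we allow the soft cells to be negative one at a time, each with weight $(1+\gamma/2)^{\min\{d,0\}}$. We prove by induction that every step at most doubles the total weight.

Let $(a,a)$ be the next cell. Let $F(t)$ be the current total weight with the condition $d_{aa}\ge0$ replaced by $d_{aa}\ge t$. By induction, $F(0)\le2^{2p}T$. Since $K$ is essential and the margins are ordered, (2.1.1) gives $F(K/2)\ge2^{-p}T$. By Lemma 2.2, $\ln F$ is concave on the integers $t\le K/2$. Therefore
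$$F(-u)\le\rho^uF(0)\quad\text{for }u\ge0,\qquad\text{where }\rho=2^{6p/K}\le1+\frac{6p}K\le1+\frac\gamma4 .$$
The total weight after the step is
$$\mathbf E\,F(-U'_a)\le F(0)\,\frac{\gamma/2}{1+\gamma/2-\rho}\le2F(0).\qquad∎$$

We give an array the weight
$$\mu(D)=\chi_\gamma(D)\big(G_K(D)-G_{K/2}(D)\big)\ge0$$
and denote by $X(D)$ the number of its negative entries. Then $\mu\{X=0\}=T_K$.

**(4.4) Lemma.** *If $K$ is essential, then $2^w\mu\{X>p\}\le mn\,2^{-p}T$.*

*Proof.* For a non-negative integer vector $u=(u_a)_{a\in W}$, let $\Phi(u)$ be the number of arrays with $d_{aa}\ge-u_a$ for all $a\in W$, with $X>p$, and with some inner entry at least $K/2$. By (4.1.3), $\mu\{X>p\}\le\mathbf E\,\Phi(U)$. We split this expectation according to the value of $|u|=\sum_au_a$.

Suppose that $|u|>K/4$. With $U'$ as in the preceding proof,
$$\frac{\mathbf P(U=u)}{\mathbf P(U'=u)}\le2^w\Big(\frac{1+\gamma/2}{1+\gamma}\Big)^{|u|}\le2^we^{-\gamma|u|/4}\le2^we^{-\kappa p/16}.$$
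Since $\Phi(u)\le T(R+u,C+u)$, Lemma 4.3 shows that these vectors $u$ contribute at most $4^we^{-\kappa p/16}T$.

Suppose now that $|u|\le K/4$, and let us fix an inner cell $(i,j)$. For $k\ge0$ and $A\subset W$, let $\nu(k,A)$ be the number of arrays with $d_{ij}\ge k$, with $-u_a\le d_{aa}<0$ for $a\in A$, and with no other negative entries. We claim that for $a\in A$ and $l\ge0$,
$$\nu(l+u_a,A)+\nu(l+u_a,A\setminus\{a\})\ \le\ \nu(l,A\setminus\{a\}). \tag{4.4.1}$$

Indeed, let us fix the entries $d_{bb}$ with $b\in A\setminus\{a\}$. They lie outside rows $a,i$ and columns $a,j$. The left hand side counts the arrays with $d_{ij}\ge l+u_a$ and $d_{aa}\ge-u_a$. The right hand side counts those with $d_{ij}\ge l$ and $d_{aa}\ge0$. After we subtract the fixed entries and these lower bounds, rows $a,i$ have the sums $(r_a+u_a,\ r_i-l-u_a)$ on the left and $(r_a,\ r_i-l)$ on the right. Columns $a,j$ behave in the same way. Since $r_a\ge r_i$ and $c_a\ge c_j$, Lemma 2.1 proves (4.4.1).

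Let $h=\lfloor K/(4w)\rfloor$, so $h\ge K/(24p)$. We move the second term of (4.4.1) to the right and sum over $l=k,\dots,k+h-1$. The right hand side telescopes. Since $\nu$ does not increase in its first argument, we get
$$h\,\nu(k+u_a+h,A)\le u_a\,\nu(k,A\setminus\{a\}).$$
We have $\sum_{a\in A}(u_a+h)\le K/2$ and $\nu(0,\emptyset)=T$. Removing the elements of $A$ one by one, we obtain
$$\nu(K/2,A)\le T\prod_{a\in A}\frac{u_a}h .$$
Now $\mathbf EU_a/h=1/(\gamma h)\le24/\kappa<1/32$. Summing over the inner cells and over the sets $A$ with $|A|>p$, we see that the vectors with $|u|\le K/4$ contribute at most $mn\,2^w32^{-p-1}T$. Hence
$$2^w\mu\{X>p\}\le\big(8^we^{-\kappa p/16}+mn\,4^w32^{-p-1}\big)T\le mn\,2^{-p}T.\qquad∎$$

**(4.5) Proposition.** *Let*
$$S_K=\sum_{A\subset W,\ |A|\le p}(-1)^{|A|}\big(Z(A,K)-Z(A,K/2)\big).$$
*Then $S_K\le T_K$ for every scale $K$. If $K$ is essential, then also $S_K\ge T_K-mn\,2^{-p}T$.*

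*Proof.* An array with $X=x$ contributes $\mu(D)\sum_{j\le p}(-1)^j\binom xj$ to $S_K$. The last sum equals $1$ for $x=0$. Since $p$ is odd, it equals $-\binom{x-1}p$ for $x\ge1$. Thus
$$0\le T_K-S_K\le2^w\mu\{X>p\},$$
and Lemma 4.4 completes the proof. ∎

## 5. The algorithm

**(5.1) Proposition.** *Let $K$ be a scale and let $Z=Z(A,J)$. One can compute, using $2^{O(p^3)}$ bit operations, rational numbers $Z^-\le Z\le Z^+$ with $Z^+-Z^-=O(\eta)\,Y(\gamma)$. The same holds for $T_0$, with $T$ in place of $Y(\gamma)$.*

*Proof.* We treat $Z$. The argument for $T_0$ is the same, with no soft cells, with $J=K_0$, and with $1/k$ in place of $a_k$.

*Step 1: configurations.* A cell is *plain* if it is neither a border cell nor an inner cell. A *configuration* assigns an integer to every plain cell, subject to the sign conditions in the definition of $Z$. It also assigns to every inner cell $(i,j)$ a number $t_{ijk}\ge0$ of *parts* of size $k$, for every $k\le J$ with $a_k>0$. We let $d_{ij}=\sum_kk\,t_{ijk}$ in the inner cells and define the border entries by (2.3.1). The weight of the configuration is
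$$\chi_\gamma(D)\prod_{i,j,k}\frac{a_k^{t_{ijk}}}{t_{ijk}!}.$$
Expanding the exponential in $\tilde g_J$, we see that $\tilde Z$ is the total weight of the configurations with non-negative border.

The plain entries and the sizes of the individual parts are called *items*. By (2.3.1), each border entry $d_\beta$ is a constant plus or minus a sum of items, which we call the items of $\beta$.

A configuration is *tame* if it has at most $M$ items and every soft entry is at least $-MK$. We can choose $M=(sp)^{O(1)}$ so that the configurations with non-negative border that are not tame have total weight at most $\eta$.

To see this, let $q$ be the least positive integer such that all soft entries are at least $-qK$. Then $\chi_\gamma(D)\le2^{1-q}$. All entries lie in $[-qK,N+qK]$ and $K\le2N$, so there are at most $(6qN)^{mn}$ choices of the plain entries. The ways to place exactly $t$ parts have total weight at most $\Lambda^t/t!$, where $\Lambda=mn(1+\log_2J)$. A configuration that is not tame has $q>M$ or $t>M-mn$. Hence the weight in question is at most
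$$2^{-(M-mn)/2}\sum_{q\ge1,\ t\ge0}(6qN)^{mn}\,2^{1-q/2}\,\frac{(2\Lambda)^t}{t!},$$
and the logarithm of the double sum is $(sp)^{O(1)}$.

*Step 2: rounding.* Let $\tau=2^{-8p}$. For every border cell $\beta$, let
$$u_\beta=1+\Big\lfloor\frac{\tau b_\beta}{2M}\Big\rfloor,\qquad l_\beta=M(u_\beta-1),\qquad\text{so that}\quad2l_\beta\le\lfloor\tau b_\beta\rfloor .$$
Let $d'_\beta$ be obtained from $d_\beta$ by rounding every item of $\beta$ down to a multiple of $u_\beta$. In a tame configuration, $|d'_\beta-d_\beta|\le l_\beta$.

For an integer $t$, let $Z_t$ and $\tilde Z_t$ be the sums $Z$ and $\tilde Z$ with the border conditions $d_\beta\ge tl_\beta$. Let $Q_t$ be the total weight of the tame configurations with $d'_\beta\ge tl_\beta$ for all $\beta$. Then
$$\tilde Z_2-\eta\ \le\ Q_1\ \le\ \tilde Z\ \le\ Q_{-1}+\eta\ \le\ \tilde Z_{-2}+\eta .$$
Since $G_J\le1$, formula (4.1.3) and Lemma 2.4 give
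$$Z_{-2}-Z_2\le\mathbf E\,\big(T^+_\tau-T^-_\tau\big)(R+U,C+U)=O(\sigma^4\tau)\,Y(\gamma)=O(\eta)\,Y(\gamma).$$
We also have $Z_2\le Y(\gamma)$ and $Y(\gamma)\ge1$. By Lemma 4.2, the numbers $e^{-\eta}Q_1$ and $e^\eta(Q_{-1}+\eta)$ enclose $Z$ and differ by $O(\eta)Y(\gamma)$. It therefore suffices to compute $Q_{\pm1}$ within relative error $O(\eta)$.

*Step 3: the size of the items.* Consider a configuration counted by $Q_{\pm1}$ and a line other than the first row and the first column. Let $\beta$ be its border cell. The margin of the line is at most $\sigma b_\beta$, because $r_1\ge N/m$ and $c_1\ge N/n$. Since $d_\beta\ge-b_\beta$, the items of $\beta$ add up to at most $(\sigma+1)b_\beta$. At most one of them is negative. In that case the line contains a soft cell, so $K\le2b_\beta$ and the negative item is at least $-2Mb_\beta$.

Hence every item of $\beta$ has absolute value at most $Hu_\beta$, where
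$$H=2M(\sigma+1+2M)/\tau=2^{O(p)}.$$
This also holds for $\beta=(1,1)$, whose unit $u_\beta$ is the largest. From now on we consider only such items.

*Step 4: dynamic programming.* We first choose the entries of the plain cells that lie in no inner line. Then we process the inner rows and columns together, in non-decreasing order of the units $u_\beta$ of their border cells.

A part in an inner cell is *opened* by the earlier of the two lines of the cell and *closed* by the later one. Processing a line consists of three actions:

* we choose its plain entries;
* for each $k$, we open some number $t$ of distinguishable parts of size $k$, with weight $a_k^t/t!$;
* we close a subset of the parts that were opened by lines of the other direction and are still open.

At the end, no part may remain open. By the multinomial theorem, this procedure gives every configuration its correct weight.

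Let $u$ be the unit of the current line. The state records the following.

1. The number of items created so far.
2. The partial sums of the rounded items of $\beta$, where $\beta$ is $(1,1)$, the border cell of a line with index in $W$, or the border cell of the current line. A part enters the sum for $(1,1)$ when it is opened. When a line is finished, we test its inequality and forget its sum. The remaining inequalities are tested at the end.
3. Separately for the parts opened by rows and by columns, the number of open parts of each size $k\in[u,Hu]$, and the total number of open parts of size less than $u$.

No open part is larger than $Hu$. A part smaller than $u$ is rounded to $0$ by the current line and by all later lines, so its size may be forgotten. Closing $t'$ of the $t$ parts recorded in one counter contributes the factor $\binom t{t'}$. Thus the state contains everything needed to continue.

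In (2) there are $O(p)$ sums, each taking $O(MH)$ values. In (3) there are $O(p\ln H)=O(p^2)$ counters, by Part (1) of Theorem 1.6, and each is at most $M$. (For $T_0$ there are only $K_0=O(p)$ sizes.) Hence there are $2^{O(p^3)}$ states.

A plain entry is an item of three border cells. Its range splits into $O(H)$ intervals on which the three rounded values are constant, and we make one transition for each interval. The weight of the transition is the number of integers in the interval or, for a soft cell, the sum of $(1+\gamma)^{\min\{d,0\}}$ over it. Such a sum is at least $e^{-\kappa pM}$, and the formula for a geometric progression computes it within relative error $\eta/w$ in time $(sp)^{O(1)}$.

All other weights are exact rational numbers with a common denominator of $(sp)^{O(1)}$ digits. Since all weights are non-negative, we obtain $Q_{\pm1}$ within relative error $O(\eta)$ using $2^{O(p^3)}$ bit operations. ∎

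**(5.2) Proposition.** *One can approximate $T$ within relative error $\epsilon$ using $\exp\{O(\ln^3(s/\epsilon))\}$ bit operations.*

*Proof.* For every scale $K$, we substitute the bounds of Proposition 5.1 into the formula for $S_K$, using lower bounds in the positive terms and upper bounds in the negative terms. We obtain $S_K^-\le S_K\le T_K$. With $T_0^-$ the computed lower bound for $T_0$, we output
$$\widehat T=T_0^-+\sum_{K\text{ a scale}}\max\{0,S_K^-\}.$$
By (4.1.1), $\widehat T\le T$.

If $K$ is not essential, its term loses at most $mn\,2^{-p}T$, by (4.1.2). If $K$ is essential, then by Proposition 4.5 and Lemma 4.3 it loses at most
$$mn\,2^{-p}T+2^{w+1}\,O(\eta)\,2^wT=O(mn\,2^{-p})\,T .$$
Hence $T-\widehat T=O(s^32^{-p})\,T\le\epsilon T$. Proposition 5.1 is used at most $2^{w+1}s+1$ times, and $p=O(\ln(s/\epsilon))$. ∎

## 6. Large margins and small margins

To prove Theorem 1.2, it remains to remove $\ln N$ from the parameter $s$. We do so by comparing tables with volumes. The volume of a zero-dimensional polytope is taken to be $1$.

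**(6.1) Lemma.** *Let $R,C$ be integer margins, all at least $L$. Let $R',C'$ be real margins, each differing from the corresponding integer margin by at most an integer $h\ge1$. If $L\ge8\sigma^6h$, then*
$$V(R',C')=\big(1+O(\sigma^6h/L)\big)\,T(R,C).$$

*Proof.* Let $x=(x_{ij})_{i,j\ge2}$ be a real point. The border entries computed from $x$ and $R',C'$ differ by at most $\sigma^2h$ from those computed from $\lfloor x\rfloor$ and $R,C$. Tiling by unit cubes, we get $T^-_\tau(R,C)\le V(R',C')\le T^+_\tau(R,C)$ for $\tau=\sigma^2h/L$. Now we apply Lemma 2.4. ∎

*Proof of Theorem 1.2.* Let $\Gamma$ be a sufficiently large constant multiple of $\sigma^8/\epsilon$. We list the number $1$, followed by all the margins in increasing order. Suppose that two consecutive terms $b,b'$ satisfy $b'\ge2\Gamma b$, and take the first such pair. Let $t=\lfloor b'/(\Gamma b)\rfloor\ge2$.

We call a line *large* if its margin is at least $b'$, and *small* otherwise. The large lines form an $m'\times n'$ block, with $m',n'\ge1$ because $\Gamma>\sigma$. We construct one table greedily and let $R_0,C_0$ be the margins of its block. We then replace every entry $d$ of the block by $\lfloor d/t\rfloor$, and let $R^*,C^*$ be the margins of the resulting $m\times n$ table.

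The ways to fill the cells outside the block so that the small lines get their sums are the same for $R,C$ and for $R^*,C^*$. Every such filling has entries at most $b$. In the first problem, it leaves for the block margins within $\sigma b$ of $R_0,C_0$. In the second problem, it leaves margins within $2\sigma b$ of $R_0/t,C_0/t$. All these margins are at least $\Gamma b/2$. By Lemma 6.1 and the homogeneity of the volume,
$$T(R,C)=\big(1+O(\sigma^7/\Gamma)\big)\,t^{(m'-1)(n'-1)}\,T(R^*,C^*).$$

The operation keeps the small margins and multiplies each large margin by $(1+O(\sigma/\Gamma))/t$. Since $\Gamma\le b'/(tb)<3\Gamma/2$, the ratio at the position just treated becomes smaller than $2\Gamma$, and the earlier ratios do not change.

After at most $\sigma$ operations, all consecutive ratios are smaller than $2\Gamma$. This takes polynomial time and introduces a relative error $O(\sigma^8/\Gamma)\le\epsilon/3$. The new total sum is at most $\sigma(2\Gamma)^\sigma$, so the new value of $s$ is $O(\sigma\ln(\sigma/\epsilon))$. We apply Proposition 5.2 with $\epsilon/3$ in place of $\epsilon$. ∎

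*Proof of Corollary 1.3.* We multiply the margins by an integer $t$ so that they become integers exceeding a sufficiently large constant multiple of $\sigma^6/\epsilon$. By Lemma 6.1, the number $t^{-(m-1)(n-1)}T(tR,tC)$ approximates $V(R,C)$ within relative error $\epsilon/3$. Now we apply Theorem 1.2. ∎

*Proof of Theorem 1.4.* We may assume that $N^\delta\ge16$, since otherwise $N$ is bounded. For a uniformly random table with any non-negative margins, let $\rho_{ij}=\mathbf P(d_{ij}\ge1)$. By Lemma 2.2,
$$\mathbf P(d_{ij}\ge k)\le\rho_{ij}^k .$$
In particular, $\mathbf Ed_{ij}\le2\rho_{ij}$ whenever $\rho_{ij}\le1/2$.

Let us fix a cell $(i,j)$ and consider a random table $D'$ with margins $R-\mathbf e_i$, $C-\mathbf e_j$. We rank its rows by decreasing sums. In each column, the probabilities that the cells are non-zero add up to at most $c_1$. By (2.1.1), these probabilities are at most $1/2$ in every row of rank at least $2c_1$. Those rows have total sum at least $N-1-2r_1c_1$. Hence the expected number of non-zero cells of $D'$ outside row $i$ and column $j$ is at least
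$$\frac{N-1-2r_1c_1}2-(r_1+c_1-2)\ \ge\ \frac N4 .$$

Given such a cell $(i',j')$, we subtract $1$ from it and add $1$ to the cells $(i,j')$ and $(i',j)$. This gives a table with margins $R,C$, and each table arises at most $r_1c_1$ times. Therefore, for the margins $R,C$,
$$\rho_{ij}=\frac{T(R-\mathbf e_i,\,C-\mathbf e_j)}{T(R,C)}\le\frac{4r_1c_1}N\le N^{-\delta/2}.$$

Let $K$ be the least power of $2$ with $N^{2-\delta K/2}\le\epsilon$. Then all but at most $\epsilon T$ tables have every entry at most $K$. Hence the following sum over tables lies between $(1-\epsilon)T$ and $T$:
$$\sum_D\prod_{i,j}g_K[d_{ij}]=\sum_{t_1+2t_2+\dots+Kt_K=N}\frac{[\mathbf x^R]\prod_k\psi_k(\mathbf x)^{t_k}\ \cdot\ [\mathbf y^C]\prod_k\psi_k(\mathbf y)^{t_k}}{\prod_kk^{t_k}\,t_k!}.$$
Here $[\mathbf x^R]$ denotes a coefficient, and the identity follows from
$$\prod_{i,j}g_K(x_iy_j)=\exp\Big\{\sum_{k\le K}\frac{\psi_k(\mathbf x)\psi_k(\mathbf y)}k\Big\}.$$

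Each coefficient in the numerator counts the ways to distribute distinguishable parts, $t_k$ of them of size $k$, among lines with prescribed sums. We compute it line by line, recording how many parts of each size remain. The total complexity is $N^{O(K)}=(N/\epsilon)^{O(1/\delta)}$. ∎
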